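\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\htt}{\operatorname{ht}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\seq}[1]{\langle #1\rangle}
\newcommand{\concat}{{}^{\frown}}

\title[Cardinal sequences and the Lindel\"of number]{Cardinal sequences of scattered spaces with bounded Lindel\"of number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the following characterization in ZFC.

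Let $\seq{\ka_\al:\al<\eta}$ be a sequence of infinite cardinals, of any length, with $\ka_\al^{++}\le\la$ for all $\al$. It is the cardinal sequence of a regular scattered space that is locally of Lindel\"of number at most $\la$ iff $\sum_{\be\ge\al}\ka_\be\le2^{\ka_\al}$ for all $\al$, $\ka_\de\le\liminf_{\al<\de}\ka_\al$ whenever $\cf(\de)>\la$, and $\eta<\la^{+++}$.

In particular, a superatomic Boolean algebra of countable width has height less than $\omega_5$, however large the continuum is. The same bound holds for regular scattered spaces of Lindel\"of number at most $\omega_2$, and for these it is optimal as soon as $2^\omega\ge\omega_4$.
\end{abstract}

\maketitle

\section{Introduction}

All spaces in this paper are Hausdorff. A space $X$ is \emph{scattered} if each of its non-empty subspaces has an isolated point. Its Cantor--Bendixson derivatives are obtained by putting $X^0=X$, removing from $X^\al$ the set $I_\al(X)$ of its isolated points to get $X^{\al+1}$, and intersecting at limits. The set $I_\al(X)$ is the $\al^{th}$ \emph{level} of $X$, and it is dense in $X^\al$. The \emph{height} $\htt(X)$ is the first $\eta$ with $X^\eta=\emptyset$. The \emph{cardinal sequence} of $X$ is $\seq{|I_\al(X)|:\al<\htt(X)}$, and the supremum of this sequence is the \emph{width} of $X$. The constant sequence with value $\ka$ and length $\eta$ is written $\seq{\ka}_\eta$.

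Compact scattered spaces are the Stone spaces of superatomic Boolean algebras, so these notions apply to such algebras as well. Deleting the finite last level of a compact scattered space leaves a locally compact scattered space, or \emph{LCS space}.

The basic problem of the subject is to describe the cardinal sequences that occur in a given class of scattered spaces. For the class of all regular spaces it was solved by Juh\'asz, Shelah, Soukup and Szentmikl\'ossy \cite{JSSS}. The only restriction on a sequence of infinite cardinals is the inequality $|X^\al|\le2^{|I_\al(X)|}$. Thus regular spaces of countable width reach every height below $(2^\omega)^+$.

For LCS spaces there is a ZFC characterization for sequences of length at most $\omega_1$ \cite{JW2}, and one under GCH for lengths below $\omega_2$ \cite{JSW}. Juh\'asz and Weiss \cite{JW} realized $\seq{\omega}_\eta$ for every $\eta<\omega_2$. Baumgartner and Shelah \cite{BS} forced an LCS space with cardinal sequence $\seq{\omega}_{\omega_2}$, and Mart\'{\i}nez \cite{M} extended this to all lengths below $\omega_3$. Sequences of the form $\seq{\ka}_\eta\concat\seq{\mu}$ with $\eta<\ka^{++}$ and $\mu$ large were forced by Mart\'{\i}nez and Soukup \cite{MS1}, who later studied locally Lindel\"of scattered $P$-spaces \cite{MS2,MS3}.

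Behind these constructions lies the question of how tall a narrow space can be when the continuum is large; see \cite{Ba,JSSS}. It is related to Shelah's theorem that $2^{\aleph_\omega}<\aleph_{\omega_4}$ if $\aleph_\omega$ is a strong limit \cite{Sh}. That theorem bounds the height of certain LCS spaces of countable width, but its proof uses additional properties supplied by pcf theory; see \cite{EV}.

We show that a weak covering property already bounds the height, and we determine exactly which cardinal sequences it allows. Call a space \emph{$\la$-Lindel\"of} if each of its open covers has a subcover of size at most $\la$. By an \emph{$L_\la$-space} we mean a regular scattered space in which every point has a $\la$-Lindel\"of neighbourhood. An LCS space is an $L_\la$-space for every $\la$. Our main result is as follows.

\begin{theorem}\label{tm:main}
Let $\la$ be an infinite cardinal, and let $s=\seq{\ka_\al:\al<\eta}$ be a sequence of infinite cardinals such that $\ka_\al^{++}\le\la$ whenever $\al+1<\eta$. Then $s$ is the cardinal sequence of an $L_\la$-space iff the following conditions hold:
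\begin{enumerate}[\rm(C1)]
\item $\sum_{\al\le\be<\eta}\ka_\be\le2^{\ka_\al}$ for every $\al<\eta$.
\item If $\de<\eta$ and $\cf(\de)>\la$, then $\ka_\de\le\ka_\al$ for all sufficiently large $\al<\de$.
\item $\eta<\la^{+++}$.
\end{enumerate}
\end{theorem}

No assumption is made on cardinal arithmetic or on the length of $s$. For sequences of the shape considered in \cite{MS1} we get the following.

\begin{corollary}
Let $\ka,\la,\mu$ be infinite cardinals with $\ka^{++}\le\la$, and let $\eta>0$. There is an $L_\la$-space with cardinal sequence $\seq{\ka}_\eta\concat\seq{\mu}$ iff $\eta<\la^{+++}$, $|\eta|+\mu\le2^\ka$, and either $\cf(\eta)\le\la$ or $\mu\le\ka$.
\end{corollary}

The two main parts of the proof give more than Theorem \ref{tm:main} requires. The upper bound needs no information on the size of the other levels, and the construction works for every $\la$.

\begin{theorem}\label{tm:upper}
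If $\ka$ is infinite and $\ka^{++}\le\la$, then an $L_\la$-space has at most $\la^{++}$ non-empty levels of size at most $\ka$.
\end{theorem}

\begin{theorem}\label{tm:lower}
Let $\la$ be an infinite cardinal. Let $s=\seq{\ka_\al:\al<\eta}$ be a sequence of infinite cardinals satisfying {\rm(C1)--(C3)}, with $\ka_\al\le\la$ whenever $\al+1<\eta$. Then $s$ is the cardinal sequence of a zero-dimensional $L_\la$-space, and $s\concat\seq{1}$ is the cardinal sequence of a zero-dimensional $\la$-Lindel\"of scattered space.
\end{theorem}

Taking $\la=\ka^{++}$ in Theorems \ref{tm:upper} and \ref{tm:main}, and $\la=\omega$ in Theorem \ref{tm:lower}, we obtain the next corollary.

\begin{corollary}\label{cor:heights}
Let $\ka$ be an infinite cardinal.
\begin{enumerate}[\rm(a)]
\item Every superatomic Boolean algebra of width $\ka$ has height less than $\ka^{+5}$.
\item $\seq{\ka}_\eta$ is the cardinal sequence of an $L_{\ka^{++}}$-space iff $\eta<\min(\ka^{+5},(2^\ka)^+)$.
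\item There is a regular Lindel\"of scattered space of countable width and height $\omega_2+1$ iff CH fails.
\end{enumerate}
\end{corollary}

Part (c) is in contrast with the compact case, where no such space exists after Cohen reals are added to a model of CH; see \cite{JSSS}.

We do not decide whether the bound in (a) is optimal. Our examples are not claimed to be locally compact, and the consistency of an LCS space of countable width and height $\omega_3$ or $\omega_4$ is not settled here. Part (b) shows that an improvement of (a) would have to use more of compactness than the $\ka^{++}$-Lindel\"of property.

The proof of Theorem \ref{tm:upper} is modelled on the proof of Shelah's bound, whose pattern is also used by Larson and Lambie-Hanson \cite{LL}. Those arguments guess clubs. An arbitrary scattered space offers no suitable clubs, and we guess sets on which a regressive function is bounded instead. The nested intervals used for Theorem \ref{tm:lower} are relatives of the trees of intervals of Mart\'{\i}nez; see \cite{MS1}.

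Section 2 contains the proof of Theorem \ref{tm:upper} and of the necessity of (C1)--(C3). In Section 3 we set up the intervals and maps from which our spaces are built. In Section 4 we prove Theorem \ref{tm:lower}, which completes the proof of Theorem \ref{tm:main}.

\section{A topological analogue of Shelah's bound}

In this section $X$ is an $L_\la$-space. We write $I_\al$ for $I_\al(X)$, and $\pi(x)=\al$ for $x\in I_\al$. By regularity, we can fix for every $x\in X$ an open neighbourhood $U_x$ such that $\overline{U_x}$ is $\la$-Lindel\"of and
\[
\overline{U_x}\cap X^{\pi(x)}=\{x\}.
\]
We often use the fact that every neighbourhood of $x$ meets $I_\al$ for all $\al\le\pi(x)$.

\begin{lemma}\label{lm:basic}
\begin{enumerate}[\rm(a)]
\item $|X^\al|\le2^{|I_\al|}$ for every $\al$.
\item If $u\in I_\de$, $\cf(\de)>\la$ and $W$ is an open neighbourhood of $u$, then $U_u\cap X^\be\subseteq W$ for some $\be<\de$.
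\item If $\omega\le\ka<\la<\cf(\de)$ and $|I_\al|\le\ka$ for cofinally many $\al<\de$, then $|I_\de|\le\ka$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is well known. A point $x\in X^\al$ is the unique point of highest level in $\overline{U_x\cap I_\al}$, so it is determined by $U_x\cap I_\al$.

(b) The set $\overline{U_u}\setminus W$ is $\la$-Lindel\"of and is covered by the increasing open sets $X\setminus X^\be$, $\be<\de$. So one of them contains it.

(c) Suppose that $Z\subseteq I_\de$ has size $\ka^+$. For distinct $u,v\in Z$, apply (b) to $u$ and $W=X\setminus\overline{U_v}$. Since $\ka^+<\cf(\de)$, there is a single $\be<\de$ for which the sets $U_u\cap X^\be$, $u\in Z$, are pairwise disjoint. Each of them meets $I_\al$ whenever $\be\le\al<\de$, which contradicts the assumption.
\end{proof}

For the rest of the section put
\[
\nu=\la^{++},\qquad\theta=\la^{+++},\qquad S=\{\ga<\nu:\cf(\ga)=\la^+\}.
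\]

\begin{definition}
Let $\omega\le\ka\le\la$. A set $Y\subseteq S$ \emph{guesses} a regressive function $g:S\to\nu$ if there is a $\be<\min Y$ such that $g(\ga)\le\be$ for every $\ga\in Y$. A \emph{$\ka$-guessing family} is a family $\mc Y$ of at most $\nu$ subsets of $S$, each of order type $\ka^+$, such that every regressive function on $S$ is guessed by a member of $\mc Y$.
\end{definition}

The iteration in the next proof is the one used by Shelah to obtain club guessing sequences \cite{Sh}.

\begin{lemma}\label{lm:guess}
If $\ka^{++}\le\la$, then there is a $\ka$-guessing family.
\end{lemma}

\begin{proof}
Fix surjections $f_\al:\la^+\to\al$ for $0<\al<\nu$ and $h_\zeta:\la\to\zeta$ for $0<\zeta<\la^+$. Let $\mc A$ consist of all the sets $(f_\al\circ h_\zeta)[i]$ with $i<\la$. Then $|\mc A|\le\nu$, and the members of $\mc A$ have size less than $\la$. Moreover,
\begin{equation}\label{eq:cover}
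\text{if $H\subseteq\nu$ and $|H|\ge\la$, then $|A\cap H|\ge\ka^+$ for some $A\in\mc A$.}
\end{equation}
Indeed, we may assume that $|H|=\la$. Then $H$ is contained in the range of some $f_\al\circ h_\zeta$. The least preimages of the points of $H$ form a subset of $\la$ of order type $\la>\ka^+$, so $\ka^+$ of them lie below some $i<\la$.

For a regressive $g:S\to\nu$ and $\be<\nu$, put
\[
H(g,\be)=\{\ga\in S:g(\ga)\le\be<\ga\}.
\]
Whenever $A\in\mc A$, $\be<\nu$ and $|A\cap H(g,\be)|\ge\ka^+$, put the set of the first $\ka^+$ elements of $A\cap H(g,\be)$ into a family $\mc Y(g)$. Thus $|\mc Y(g)|\le\nu$.

Suppose that no $\mc Y(g)$ is a $\ka$-guessing family. We define a pointwise non-decreasing sequence $\seq{g_i:i\le\la}$ of regressive functions. Let $g_0=0$. Given $g_i$, take a regressive function guessed by no member of $\mc Y(g_i)$, and let $g_{i+1}$ be its pointwise maximum with $g_i$. No member of $\mc Y(g_i)$ guesses $g_{i+1}$. At limit stages take pointwise suprema. These are regressive because the points of $S$ have cofinality $\la^+$.

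By Fodor's Lemma, $H(g_\la,\be)$ is stationary for some $\be<\nu$. By \eqref{eq:cover}, choose $A\in\mc A$ with $|A\cap H(g_\la,\be)|\ge\ka^+$. The sets $A\cap H(g_i,\be)$ decrease with $i$, and $|A|<\la$. Hence for some $i<\la$,
\[
A\cap H(g_i,\be)=A\cap H(g_{i+1},\be).
\]
This set has size at least $\ka^+$. Its first $\ka^+$ elements form a member of $\mc Y(g_i)$ which guesses $g_{i+1}$, a contradiction.
\end{proof}

\begin{proposition}\label{pr:core}
Assume that $\omega\le\ka\le\la$ and that there is a $\ka$-guessing family $\mc Y$. Then there is no continuous strictly increasing function $\ell:\theta\to\htt(X)$ such that $|I_{\ell(\al)}|\le\ka$ whenever $\al$ is a successor ordinal or has cofinality $\la^+$.
\end{proposition}

\begin{proof}
Suppose that $\ell$ is such a function. Call $B\subseteq X$ \emph{bounded} if $\overline B\cap X^{\ell(\al)}=\emptyset$ for some $\al<\theta$, and let $b(B)$ be the least such $\al$. For $w\in X$ and $\al<\theta$ put
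\[
V(w,\al)=I_{\pi(w)}\cap\bigcup\{U_u:u\in I_{\ell(\al)},\ w\in U_u\}.
\]

We define a continuous strictly increasing function $e:\nu+1\to\theta$, and we write $m=\ell\circ e$. Let $e(0)=0$. When $e$ has been defined on $\xi+1$, consider the sets
\[
B(w,Y,\xi)=\bigcup\{V(w,e(\ga)):\ga\in Y,\ \ga\le\xi\},
\]
where $Y\in\mc Y$ and $w\in I_{m(\be+1)}$ for some $\be<\xi$. Choose a successor ordinal $e(\xi+1)>e(\xi)$ such that
\begin{equation}\label{eq:e}
b(B)<e(\xi+1)\quad\text{for each of these sets $B$ that is bounded.}
\end{equation}
This is possible, as each $I_{m(\be+1)}$ has size at most $\ka$, so that at most $\nu$ sets are involved.

Now pick $x\in I_{m(\nu)}$ and an open set $K$ with $x\in K\subseteq\overline K\subseteq U_x$. Let $\ga\in S$. Then $\cf(m(\ga))=\la^+$ and $|I_{m(\ga)}|\le\ka$. Every $u\in I_{m(\ga)}$ lies in one of the open sets $U_x$ and $X\setminus\overline K$. So, by Lemma \ref{lm:basic}(b) and the continuity of $m$, there is a $g(\ga)<\ga$ such that for every $u\in I_{m(\ga)}$,
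\begin{equation}\label{eq:g}
U_u\cap X^{m(g(\ga))}\text{ is contained in $U_x$ or disjoint from $K$.}
\end{equation}

Take $Y\in\mc Y$ and $\be<\min Y$ with $g(\ga)\le\be$ for all $\ga\in Y$. Put $I=I_{m(\be+1)}$, and note that $|I|\le\ka$. For each $\ga\in Y$ choose
\[
u_\ga\in K\cap I_{m(\ga)}\quad\text{and}\quad w_\ga\in K\cap U_{u_\ga}\cap I.
\]
There are a point $w$ and a set $Y'\subseteq Y$ of size $\ka^+$ such that $w_\ga=w$ for all $\ga\in Y'$. Since $w\in K\cap I$, it follows from \eqref{eq:g} that $V(w,e(\ga))\subseteq U_x$ for every $\ga\in Y$. Therefore the sets
\[
B_\ga=\bigcup\{V(w,e(\ga')):\ga'\in Y\cap\ga\}\qquad(\ga\in Y)
\]
are contained in $U_x$, and so they are bounded.

Let $\ga\in Y'$. As $|Y\cap\ga|\le\ka<\cf(\ga)$, there is a $\xi$ with $\be<\xi<\ga$ and $Y\cap\ga\subseteq\xi$. Then $B_\ga=B(w,Y,\xi)$, and \eqref{eq:e} gives $b(B_\ga)<e(\ga)$. Hence $u_\ga\notin\overline{B_\ga}$, and we can choose
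\[
y_\ga\in(U_{u_\ga}\setminus\overline{B_\ga})\cap I.
\]
Since $w\in U_{u_\ga}$, we have $y_\ga\in V(w,e(\ga))$. So if $\ga<\ga'$ are in $Y'$, then $y_\ga\in B_{\ga'}$ and $y_{\ga'}\notin B_{\ga'}$. We have found $\ka^+$ distinct points of $I$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:upper}]
Suppose that there are at least $\theta$ ordinals $\al<\htt(X)$ with $|I_\al|\le\ka$. Choose a continuous strictly increasing $\ell:\theta\to\htt(X)$ whose values at successor ordinals are among them. By Lemma \ref{lm:basic}(c), we also have $|I_{\ell(\al)}|\le\ka$ when $\cf(\al)=\la^+$. This contradicts Lemma \ref{lm:guess} and Proposition \ref{pr:core}.
\end{proof}

\begin{corollary}\label{cor:nec}
In Theorem \ref{tm:main}, conditions {\rm(C1)--(C3)} are necessary.
\end{corollary}

\begin{proof}
(C1) is Lemma \ref{lm:basic}(a). The terms $\ka_\al$ with $\al+1<\eta$ are less than $\la$, so they take at most $\la$ values. If (C2) fails at $\de$, then a single value $\ka<\ka_\de$ occurs cofinally often below $\de$, contrary to Lemma \ref{lm:basic}(c). If (C3) fails, then a single value $\ka$ with $\ka^{++}\le\la$ occurs $\theta$ times, contrary to Theorem \ref{tm:upper}.
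\end{proof}

Proposition \ref{pr:core} also shows that there is no $\la$ for which the length in Theorem \ref{tm:lower} can be increased merely by assuming that the continuum is large.

\begin{corollary}
In a c.c.c.\ extension of a model of GCH, for every infinite $\la$, each $L_\la$-space of width at most $\la$ has height less than $\la^{+++}$.
\end{corollary}

\begin{proof}
Let $\mc Y$ be the family of ground model subsets of $S$ of order type $\la^+$. It has size $\nu$. By the c.c.c., each regressive function on $S$ is dominated by a regressive function from the ground model. By Fodor's Lemma in the ground model, the latter is guessed by a member of $\mc Y$. Now apply Proposition \ref{pr:core} with $\ka=\la$ and with $\ell$ the identity.
\end{proof}

\section{Combinatorial notions}

From now on, $\la$ and $s=\seq{\ka_\al:\al<\eta}$ satisfy the hypotheses of Theorem \ref{tm:lower}. Call an ordinal \emph{low} if it is zero, a successor, or a limit of cofinality at most $\la$. Otherwise call it \emph{high}. Put
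\[
E_1=\{\ga<\eta:\cf(\ga)=\la^+\},\qquad
E_2=\{\de<\eta:\cf(\de)=\la^{++}\}\cup\{\eta\}.
\]
By (C3), every high ordinal below $\eta$ belongs to $E_1\cup E_2$. The ordinal $\eta$ is put into $E_2$ only to simplify notation.

Lemma \ref{lm:basic}(b) indicates what the construction has to achieve. For each high $\ga$ we shall project the levels just below $\ga$ onto level $\ga$, so that every basic open set is eventually a union of fibres. We begin with the domains of these projections. Put $D_\eta=[0,\eta]$.

\begin{lemma}\label{lm:intervals}
There are intervals $D_\al=[d_\al,\al]$, for $\al<\eta$, such that:
\begin{enumerate}[\rm(D1)]
\item $d_\al$ is low, and $d_\al=\al$ if $\al$ is low.
\item $\ka_\al\le\ka_\tau$ for every $\tau\in D_\al$.
\item If $\de\in E_2$ and $\al\in D_\de$, then $D_\al\subseteq D_\de$.
\item Each $\al$ belongs to $D_\de$ for only finitely many $\de\in E_2$.
\end{enumerate}
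\end{lemma}

\begin{proof}
We first prove the following statement by induction on $\al\le\eta$. If $\be\le\al$ and $\cf(\be)\ne\la^{++}$, then there are intervals $D_\de=[d_\de,\de]\subseteq[\be,\al)$, for $\de\in E_2\cap[\be,\al)$, such that each $d_\de$ is a successor, (D2) holds, any two of the intervals are nested or disjoint, and every ordinal lies in only finitely many of them.

We may assume that $\be<\al$. Let $\al=\de+1$. If $\de\notin E_2$, use the intervals obtained for $[\be,\de)$. If $\de\in E_2$, then $\be<\de$, and by (C2) there is a successor ordinal $d_\de\in(\be,\de)$ for which (D2) holds. Add $D_\de$ to the intervals obtained for $[\be,d_\de)$ and for $[d_\de,\de)$.

If $\al$ is a limit, take a continuous increasing sequence $\seq{\be_i:i<\cf(\al)}$ cofinal in $\al$, such that $\be_0=\be$ and every $\be_{i+1}$ is a successor. Since $\cf(\al)\le\la^{++}$, no $\be_i$ has cofinality $\la^{++}$. Put together the intervals obtained for the sets $[\be_i,\be_{i+1})$. This ends the induction.

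The statement for $[0,\eta)$ provides $D_\de$ for $\de\in E_2\cap\eta$. For low $\al<\eta$ put $D_\al=\{\al\}$. If $\ga\in E_1$, there are finitely many $\de\in E_2$ with $\ga\in D_\de$, and each of these intervals starts below $\ga$. So by (C2), any sufficiently large successor ordinal $d_\ga<\ga$ satisfies (D2) and (D3).
\end{proof}

\begin{definition}
A \emph{cell} is a non-empty interval $[\be,\xi]\subseteq D_\xi$, where $\xi<\eta$ and $\be$ is low.
\end{definition}

If a high ordinal $\ga$ belongs to a cell, then so do all sufficiently large ordinals below $\ga$. This applies in particular to the cells $D_\xi$.

\begin{lemma}\label{lm:cells}
If $\al<\eta$ is low or belongs to $E_1$, then $[0,\al)$ has a partition into cells.
\end{lemma}

\begin{proof}
We use induction on $\al$, the case $\al=0$ being trivial. If $\al=\xi+1$, add $D_\xi$ to a partition of $[0,d_\xi)$. If $\al$ is a limit, then $\cf(\al)\le\la^+$. So there is a continuous increasing sequence $\seq{\be_i:i<\cf(\al)}$ of low ordinals cofinal in $\al$, with $\be_0=0$. Intersect the cells of a partition of $[0,\be_{i+1})$ with $[\be_i,\be_{i+1})$. The non-empty intersections are cells, and as $i$ varies they partition $[0,\al)$.
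\end{proof}

Fix such a partition for every $\al$ as in Lemma \ref{lm:cells}. For $\tau<\al$, let $n(\al,\tau)$ be the largest element of the cell of this partition that contains $\tau$. If $\xi=n(\al,\tau)$, then
\begin{equation}\label{eq:n}
\tau\le\xi<\al,\qquad\tau\in D_\xi,\qquad n(\al,\sigma)=\xi\text{ for all }\sigma\in[\tau,\xi].
\end{equation}

There is no such partition when $\cf(\al)=\la^{++}$, and these ordinals are treated differently. An \emph{ancestor} of $\al<\eta$ is an ordinal $\de\in E_2$ such that $\de>\al$ and $\al\in D_\de$. Let $p(\al)$ be the least ancestor of $\al$. By (D3) and (D4), the ancestors of $\al$ form a finite sequence
\[
p(\al)<p(p(\al))<\dots<\eta.
\]
Also by (D3), if $\tau\in D_\ga$, then every ancestor of $\ga$ is an ancestor of $\tau$.

Let $T_\al=\{\al\}\times\ka_\al$ for $\al<\eta$, and let $T_\eta=\{\infty\}$. We write $\pi(w)=\al$ for $w\in T_\al$, and $T(D)=\bigcup_{\al\in D}T_\al$. By (D2), we can fix for each $\al<\eta$ a surjection
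\[
c_\al:T_\al\to T_{p(\al)}
\]
all of whose fibres have size $\ka_\al$. For $\de\in E_2$ we define $\Phi_\de:T(D_\de)\to T_\de$ as follows. It is the identity on $T_\de$. On any other $T_\al$ with $\al\in D_\de$, it is the composition of the maps $c_\al,c_{p(\al)},\dots$ leading from $T_\al$ to $T_\de$.

The remaining projections are built from independent functions. We use the Hewitt--Marczewski--Pondiczery Theorem \cite[2.3.15]{E}: if $\ka$ is infinite, then a product of at most $2^\ka$ spaces of density at most $\ka$ has density at most $\ka$.

\begin{lemma}\label{lm:indep}
Let $\xi<\eta$. There are functions
\begin{align*}
g^\ga_\xi&:T_\xi\to T_\ga&&(\ga\in E_1,\ d_\ga\le\xi<\ga),\\
h^z_\xi&:T_\xi\to2&&(\xi<\pi(z)<\eta)
\end{align*}
with the following properties:
\begin{enumerate}[\rm(a)]
\item $c_\ga(g^\ga_\xi(w))=\Phi_{p(\ga)}(w)$ for all $w\in T_\xi$.
\item Suppose that we are given a point $v\in T_{p(\xi)}$, points $t_\ga\in T_\ga$ with $c_\ga(t_\ga)=\Phi_{p(\ga)}(v)$ for finitely many of the indices $\ga$, and values $i_z\in2$ for finitely many of the indices $z$. Then there are infinitely many $w\in T_\xi$ such that $c_\xi(w)=v$, $g^\ga_\xi(w)=t_\ga$ and $h^z_\xi(w)=i_z$ for all these $\ga$ and $z$.
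\end{enumerate}
\end{lemma}

\begin{proof}
Fix $v\in T_{p(\xi)}$. For each index $\ga$, the ordinal $p(\ga)$ is an ancestor of $\xi$. So $\Phi_{p(\ga)}(v)$ is defined, and it equals $\Phi_{p(\ga)}(w)$ whenever $c_\xi(w)=v$. Consider the product of discrete spaces
\[
P_v=\prod_\ga c_\ga^{-1}\{\Phi_{p(\ga)}(v)\}\times\prod_z2.
\]
Its factors are non-empty, and they have size at most $\ka_\xi$ by (D2). There are at most $2^{\ka_\xi}$ of them by (C1). Hence $P_v$ has a dense subset of size at most $\ka_\xi$. Map $c_\xi^{-1}\{v\}$ onto this subset so that every value is taken infinitely often. On $c_\xi^{-1}\{v\}$, let $g^\ga_\xi$ and $h^z_\xi$ be the coordinates of this map.
\end{proof}

Now we define $\Phi_\ga:T(D_\ga)\to T_\ga$ for $\ga\in\eta\setminus E_2$, by recursion on $\ga$. It is the identity on $T_\ga$, and for low $\ga$ there is nothing more to define. If $\ga\in E_1$ and $d_\ga\le\pi(w)<\ga$, put
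\begin{equation}\label{eq:phi}
\Phi_\ga(w)=g^\ga_\xi(\Phi_\xi(w)),\quad\text{where }\xi=n(\ga,\pi(w)).
\end{equation}

\begin{lemma}\label{lm:ancestor}
If $\de$ is an ancestor of $\ga$, then $\Phi_\de(\Phi_\ga(w))=\Phi_\de(w)$ for every $w\in T(D_\ga)$.
\end{lemma}

\begin{proof}
We use induction on $\ga$. The statement is trivial if $w\in T_\ga$, and for $\ga\in E_2$ it is immediate from the definition. Let $\ga\in E_1$, $\pi(w)<\ga$ and $\xi=n(\ga,\pi(w))$. Lemma \ref{lm:indep}(a), followed by the maps leading from $T_{p(\ga)}$ to $T_\de$, shows that $\Phi_\de\circ g^\ga_\xi=\Phi_\de$ on $T_\xi$. Since $\de$ is an ancestor of $\xi$, the induction hypothesis gives
\[
\Phi_\de(\Phi_\ga(w))=\Phi_\de(\Phi_\xi(w))=\Phi_\de(w).\qedhere
\]
\end{proof}

Let $\ga<\eta$ be high. We say that a function $F$ is \emph{stable at $\ga$} if for all sufficiently large $\tau<\ga$ and all $w\in T_\tau$, the values $F(w)$ and $F(\Phi_\ga(w))$ are defined and equal.

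\begin{lemma}\label{lm:stable}
If $\de<\eta$ and $\ga\in D_\de$ is high, then $\Phi_\de$ is stable at $\ga$.
\end{lemma}

\begin{proof}
We use induction on $\de$. The case $\ga=\de$ is trivial, so let $\ga<\de$. Then $\de$ is high. If $\de\in E_2$, apply Lemma \ref{lm:ancestor}. If $\de\in E_1$, put $\xi=n(\de,\ga)$. All sufficiently large $\tau\le\ga$, including a final segment of the ordinals below $\ga$, lie in $D_\de$ and satisfy $n(\de,\tau)=\xi$. On these levels $\Phi_\de=g^\de_\xi\circ\Phi_\xi$, and $\Phi_\xi$ is stable at $\ga$ by the induction hypothesis.
\end{proof}

\section{Proof of the Main Theorem}

By Corollary \ref{cor:nec}, it remains to prove Theorem \ref{tm:lower}. The underlying set of our space is $T=T([0,\eta))$. For $z\in T$ with $\pi(z)=\ep$ we define $U(z)\subseteq T$ as follows. Let $w\in T_\tau$.
\begin{enumerate}[(U1)]
\item If $\tau>\ep$, then $w\notin U(z)$.
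\item If $\tau\in D_\ep$, then $w\in U(z)$ iff $\Phi_\ep(w)=z$.
\item If $\tau<d_\ep$, then $w\in U(z)$ iff $h^z_\xi(\Phi_\xi(w))=1$, where $\xi=n(d_\ep,\tau)$.
\end{enumerate}
Let $X$ be the space on $T$ generated by the sets $U(z)$ and their complements. We have
\begin{equation}\label{eq:top}
U(z)\cap T([\pi(z),\eta))=\{z\},
\end{equation}
so $X$ is Hausdorff and zero-dimensional.

\begin{lemma}\label{lm:dense}
If $\tau<\sigma<\eta$, then every point of $T_\sigma$ is in the closure of $T_\tau$.
\end{lemma}

\begin{proof}
Let $x\in T_\sigma$, and let $Z\subseteq T$ be finite. We have to find a $w\in T_\tau$ such that
\begin{equation}\label{eq:goal}
w\in U(z)\iff x\in U(z)\qquad\text{for all }z\in Z.
\end{equation}
By (U1), we may assume that $\pi(z)\ge\tau$ for all $z\in Z$. Let $Z'=\{z\in Z:\tau<d_{\pi(z)}\}$, and put $\xi_z=n(d_{\pi(z)},\tau)$ for $z\in Z'$.

Let $A$ be the least set of ordinals such that:
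\begin{itemize}
\item $A$ contains $\tau$ and its ancestors;
\item $A$ contains $\pi(z)$ for $z\in Z\setminus Z'$, and $\xi_z$ for $z\in Z'$;
\item if $\ga\in A\cap E_1$ and $\ga>\tau$, then $n(\ga,\tau)\in A$.
\end{itemize}
The set $A$ is finite, because $n(\ga,\tau)<\ga$. We have $\tau\in D_\ga$ for every $\ga\in A$. Hence $p(\ga)\in A$ for every $\ga\in A\cap\eta$.

We shall choose points $t_\xi\in T_\xi$, for $\xi\in A$, so that the following hold for every $\xi\in A\cap\eta$:
\begin{enumerate}[(i)]
\item $c_\xi(t_\xi)=t_{p(\xi)}$.
\item If $\ga\in A\cap E_1$, $\ga>\tau$ and $n(\ga,\tau)=\xi$, then $g^\ga_\xi(t_\xi)=t_\ga$.
\item If $z\in Z'$ and $\xi_z=\xi$, then $h^z_\xi(t_\xi)=1$ iff $x\in U(z)$.
\item If $\xi<\sigma$, then $t_\xi\notin Z$.
\end{enumerate}

If $\xi\ge\sigma$, then $\sigma\in D_\xi$, and we put $t_\xi=\Phi_\xi(x)$. Here (i) follows from Lemma \ref{lm:ancestor}. Since $\sigma\in[\tau,\xi]$, conditions (ii) and (iii) follow from \eqref{eq:n} together with \eqref{eq:phi} and (U3), respectively.

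We treat the ordinals $\xi\in A\cap\sigma$ in decreasing order. For each $\ga$ as in (ii), condition (i) for the ordinals above $\xi$ gives
\[
c_\ga(t_\ga)=t_{p(\ga)}=\Phi_{p(\ga)}(t_{p(\xi)}).
\]
So Lemma \ref{lm:indep}(b), with $v=t_{p(\xi)}$, provides infinitely many points satisfying (i)--(iii). Let $t_\xi$ be one of them outside $Z$.

Put $w=t_\tau$. We check by increasing induction that $\Phi_\ga(w)=t_\ga$ for every $\ga\in A$. This is trivial for $\ga=\tau$. If $\ga>\tau$, then $\ga\in E_1\cup E_2$, because $\tau\in D_\ga$. For $\ga\in E_2$ the equality follows from (i), and for $\ga\in E_1$ it follows from (ii), \eqref{eq:phi} and the induction hypothesis.

Now \eqref{eq:goal} holds for $z\in Z'$ by (iii) and (U3). Let $z\in Z\setminus Z'$ and $\ep=\pi(z)$. Then $w\in U(z)$ iff $t_\ep=z$. If $\ep\ge\sigma$, this means that $\Phi_\ep(x)=z$, that is, $x\in U(z)$. If $\ep<\sigma$, then $w\notin U(z)$ by (iv), and $x\notin U(z)$ by (U1).
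\end{proof}

By \eqref{eq:top} and Lemma \ref{lm:dense}, the set of isolated points of $T([\tau,\eta))$ is exactly $T_\tau$. It follows by induction that $X^\tau=T([\tau,\eta))$ for $\tau\le\eta$. So $X$ is scattered, and its cardinal sequence is $s$.

\begin{lemma}\label{lm:Ustable}
For every $z\in T$, the characteristic function of $U(z)$ is stable at every high $\ga<\eta$.
\end{lemma}

\begin{proof}
Let $\ep=\pi(z)$. If $\ga>\ep$, the function vanishes on $T((\ep,\ga])$. If $\ga\in D_\ep$, use (U2) and Lemma \ref{lm:stable}. If $\ga<d_\ep$, put $\xi=n(d_\ep,\ga)$. On $T_\ga$ and on all sufficiently high levels below $\ga$, the function equals $h^z_\xi\circ\Phi_\xi$. So Lemma \ref{lm:stable} applies again.
\end{proof}

\begin{lemma}\label{lm:lindelof}
Every $U(z)$ is $\la$-Lindel\"of.
\end{lemma}

\begin{proof}
We first show by induction that $T([0,\ga])$ is $\la$-Lindel\"of for every $\ga<\eta$ with $\ka_\ga\le\la$. If $\ga$ is low, this set is the union of $T_\ga$ and at most $\la$ sets of the form $T([0,\be])$ with $\be<\ga$, and we are done.

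Let $\ga$ be high, and let $\mc W$ be a cover of $T([0,\ga])$ by open subsets of $X$. For each $u\in T_\ga$ choose a neighbourhood $W_u$ that is contained in a member of $\mc W$ and is a Boolean combination of finitely many sets $U(z)$. Altogether at most $\la$ sets $U(z)$ are involved. By Lemma \ref{lm:Ustable}, and since $\cf(\ga)>\la$, there is a $\be\in[d_\ga,\ga)$ such that none of them separates $w$ from $\Phi_\ga(w)$ for any $w\in T((\be,\ga])$. Thus $w\in W_{\Phi_\ga(w)}$ for all such $w$. So $T((\be,\ga])$ is covered by at most $\la$ members of $\mc W$, and the induction hypothesis takes care of $T([0,\be])$.

Now let $z\in T_\ep$. If $\ka_\ep\le\la$, then $U(z)$ is a closed subset of the $\la$-Lindel\"of space $T([0,\ep])$. Otherwise $\ep+1=\eta$, and $\ep$ is low by (C2). In this case $T([0,\ep))\cup\{z\}$ is a union of at most $\la$ many $\la$-Lindel\"of sets, and $U(z)$ is a closed subset of it.
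\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:lower}]
We have shown that $X$ is a zero-dimensional $L_\la$-space with cardinal sequence $s$.

Give $T\cup\{\infty\}$ the topology generated by the sets $U(z)$, $z\in T$, and their complements. This space is Hausdorff and zero-dimensional, and it contains $X$ as an open subspace. The complement of a basic neighbourhood of $\infty$ is a finite union of sets $U(z)$, so the space is $\la$-Lindel\"of by Lemma \ref{lm:lindelof}.

Finally, let $\tau<\eta$ and let $Z\subseteq T$ be finite. Choose $x\in T\setminus Z$ whose level is at least $\tau$ and at least the level of every point of $Z$. Then $x\notin\bigcup_{z\in Z}U(z)$ by \eqref{eq:top}. By Lemma \ref{lm:dense}, the complement of this union meets $T_\tau$. So $\infty$ is in the closure of every $T_\tau$, and the cardinal sequence of $T\cup\{\infty\}$ is $s\concat\seq{1}$.
\end{proof}

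Together with Corollary \ref{cor:nec}, this proves Theorem \ref{tm:main}.

\end{document}
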